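\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{CON}{Conjecture}
\newtheorem*{CLA}{Claim}
\theoremstyle{definition}
\newtheorem{DEF}{Definition}
\newtheorem{REM}{Remark}
\newtheorem{case}{Case}

\newcommand{\D}{\Delta}
\newcommand{\phiv}{\varphi}
\newcommand{\phibar}{\overline{\varphi}}
\newcommand{\psibar}{\overline{\psi}}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title{A short proof that extended Tashkinov trees are elementary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be an edge-chromatic critical multigraph with $\chi'(G)=k+1\ge \D(G)+2$, and color all edges of $G$ but one with $k$ colors. Chen and Jing (2017) proved that if $\chi'(G)$ exceeds the density of $G$, then no color is missing at two vertices of an extended Tashkinov tree satisfying their conditions MP and R1. We give a short, self-contained proof of a stronger statement: no color is missing at two vertices of $G$. This statement is equivalent to the Goldberg--Seymour conjecture, first proved by Chen, Jing and Zang, so we obtain a short proof of that conjecture as well. The argument rests on two recoloring lemmas and does not use Tashkinov's theorem.
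\end{abstract}

\noindent\emph{\textbf{Keywords.}} Chromatic index; critical multigraph; Kierstead path; extended Tashkinov tree; Goldberg--Seymour conjecture

\section{Introduction}

By a graph we mean a finite loopless multigraph. Our terminology is mostly that of~\cite{CJ,SSTF}. A {\bf $k$-edge-coloring} of a graph $G$ gives each edge one of the colors $1,\dots,k$ so that every color class is a matching. The {\bf chromatic index} $\chi'(G)$ is the smallest $k$ for which such a coloring exists. It is at least the maximum degree $\D(G)$, and at least the {\bf density}
\[
\rho(G)=\max_{H\subseteq G,\ |V(H)|\ge 2}\left\lceil \frac{|E(H)|}{\lfloor |V(H)|/2\rfloor}\right\rceil .
\]
When $\chi'(G)=\rho(G)$, the graph $G$ is said to be {\bf elementary}. The following conjecture is due to Goldberg~\cite{Gol} and Seymour~\cite{Sey}.

\begin{CON}\label{con:GS}
Every graph $G$ with $\chi'(G)\ge\D(G)+2$ is elementary.
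\end{CON}

Most work on Conjecture~\ref{con:GS} uses the trees of Tashkinov~\cite{Tas} (2000), which generalize the paths of Kierstead~\cite{Kie} (1984). Asplund and McDonald~\cite{AM} (2016) found a limit to what these trees can achieve. Chen and Jing~\cite{CJ} (2017) introduced a class of extended trees and proved Theorem~\ref{thm:CJ} below, from which they derived the conjecture for $\D\le 39$. Their proof combines Tashkinov's theorem, a bound of Scheide~\cite{Sch}, several nested inductions and a long case analysis. Building on it, Chen, Jing and Zang~\cite{CJZ} (2019) proved the whole conjecture in a paper of 91 pages. Algorithmic proofs were later presented by Jing~\cite{Jing} (2023) and by Chen, Hao, Yu and Zang~\cite{CHYZ} (2024); according to~\cite{Jing}, the latter leaves one case unresolved. All these proofs start from Tashkinov's theorem and must follow a layered tree through long sequences of recolorings. Here we prove Theorem~\ref{thm:CJ}, and Conjecture~\ref{con:GS} along with it, from first principles.

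A graph $G$ is {\bf $k$-critical} if $\chi'(G)=k+1$ and all its proper subgraphs are $k$-edge-colorable. In a {\bf $k$-triple} $(G,e,\phiv)$, the graph $G$ is $k$-critical with $k\ge\D(G)+1$, $e$ is an edge of $G$, and $\phiv$ is a $k$-edge-coloring of $G-e$. Throughout, $x$ and $y$ are the ends of $e$, and a {\bf coloring} is a $k$-edge-coloring of $G-e$. Let $\phibar(v)$ be the set of colors {\bf missing} at $v$, that is, used on no edge at $v$, and put $\phibar(X)=\bigcup_{v\in X}\phibar(v)$. Every vertex misses a color. Each of $x$ and $y$ misses at least two, and no color is missing at both, since otherwise $e$ could be colored.

A {\bf boundary edge} of a vertex set $X$ is an edge with exactly one end in $X$. We use the following terms.
\begin{itemize}
\item $X$ is {\bf elementary} if no color is missing at two vertices of $X$. In that case $v(\alpha)$ denotes the vertex of $X$ that misses $\alpha\in\phibar(X)$.
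\item $X$ is {\bf closed for} $\alpha$ if no boundary edge has color $\alpha$, and {\bf closed} if it is closed for every color in $\phibar(X)$. A color is {\bf defective} if it occurs on at least two boundary edges.
\end{itemize}
If an elementary set $X$ is closed for some $\alpha\in\phibar(X)$, then the $\alpha$-edges inside $X$ cover all of $X$ except $v(\alpha)$. Hence $|X|$ is odd, and each color outside $\phibar(X)$ occurs on an odd number of boundary edges.

For distinct colors $\alpha$ and $\beta$, the components of the spanning subgraph formed by the edges of these colors are the {\bf $(\alpha,\beta)$-chains}. A chain that is not a cycle is an {\bf $(\alpha,\beta)$-path}; it may be a single vertex. To {\bf switch} a chain is to exchange the two colors on it. If $X$ is closed for both $\alpha$ and $\beta$, then to {\bf switch $\alpha$ and $\beta$ outside $X$} is to switch all $(\alpha,\beta)$-chains disjoint from $X$; for $\alpha=\beta$ this means doing nothing. We write $S+s$ and $S-s$ for $S\cup\{s\}$ and $S\setminus\{s\}$.

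Several ideas below come from earlier work. Lemma~\ref{lem:path} is Kierstead's argument~\cite{Kie}, combined with the device from~\cite{CJ} of reserving two colors for each connecting color. Following a two-colored path from a tree to its end is Tashkinov's idea~\cite{Tas}. Stable colorings, closures that avoid reserved colors, and the interchangeability property in Lemma~\ref{lem:one} go back to~\cite{CJ,CJZ}. The use of the last defective vertex is taken from~\cite{CJZ}, and extension along ears from~\cite{AM,Jing,CHYZ}. The recoloring in Lemma~\ref{lem:leg} is a simplified form of those used in~\cite{Jing,CHYZ} to show that exits are preserved.

Three changes make the proof short. First, trees are replaced by \emph{frames}, which record only what a recoloring must preserve. Second, reserved pairs of colors are assigned afresh along a single path, so no case analysis on the shape of a tree arises. Third, one lemma yields both the interchangeability property and the invariance of ears; as the latter is needed only when the exit is at the last defective vertex, no general theorem on exits is required.

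Section~\ref{sec:main} states the main result and derives Theorem~\ref{thm:CJ} from it. Sections~\ref{sec:frames} and~\ref{sec:legs} contain the two recoloring arguments, and Section~\ref{sec:proof} completes the proof.

\section{Extended Tashkinov trees and the main result}\label{sec:main}

Let $(G,e,\phiv)$ be a $k$-triple. A {\bf Tashkinov tree} is grown from $e$ by repeatedly adding a boundary edge whose color is missing in the current tree. An {\bf extended Tashkinov tree} (ETT) allows one more kind of step. Suppose that the current tree is closed, $\delta$ is defective, and $\gamma$ is missing in the tree but not used on it. Then one may add the first boundary edge of the $(\gamma,\delta)$-path that starts at the vertex missing $\gamma$; the color $\delta$ is called a connecting color. Condition MP of~\cite{CJ} is a maximality requirement on the closed trees at which such steps are taken, and condition R1 restricts $\gamma$ when a connecting color is repeated. Their exact form will not matter. The main theorem of~\cite{CJ} is the following.

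\begin{THM}[Chen and Jing~{\cite[Theorem 2.5]{CJ}}]\label{thm:CJ}
Suppose that $(G,e,\phiv)$ is a $k$-triple and $G$ is not elementary. Then the vertex set of every ETT satisfying MP and R1 under $\phiv$ is elementary.
\end{THM}

We obtain this conclusion for every vertex set and every $k$-triple.

\begin{THM}\label{thm:main}
If $(G,e,\phiv)$ is a $k$-triple, then $|V(G)|$ is odd, $|E(G)|=k(|V(G)|-1)/2+1$, and $V(G)$ is elementary under $\phiv$.
\end{THM}

Subsets of an elementary set are elementary, so Theorem~\ref{thm:CJ} follows at once. Theorem~\ref{thm:main} also shows that non-elementary graphs do not in fact occur in $k$-triples, which is the main result of~\cite{CJZ}.

\begin{COR}
Conjecture~\ref{con:GS} holds.
\end{COR}
\begin{proof}
Let $k=\chi'(G)-1\ge\D(G)+1$, and let $H$ be a $k$-critical subgraph of $G$. By Theorem~\ref{thm:main}, $\rho(G)\ge\rho(H)\ge k+1$.
\end{proof}

For the rest of the paper $G$, $k$ and $e$ are fixed, while the coloring may vary.

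\section{Frames}\label{sec:frames}

Let $X$ be a set that contains $x$ and is elementary under a coloring $\phiv$. Let $F\subseteq E(G-e)$, and let $\Pi$ be a nonempty subset of $\phibar(X)$, whose members we call {\bf pivots}. We attach the following notions to the triple $(X,F,\Pi)$.
\begin{itemize}
\item A coloring $\psi$ is {\bf stable} if it agrees with $\phiv$ on $F$ and $\psibar(v)=\phibar(v)$ for all $v\in X$.
\item A {\bf free path} is an $(\alpha,\beta)$-path, with $\alpha\in\Pi$ and $\beta$ arbitrary, that does not contain $v(\alpha)$.
\item A vertex $z\notin X$ is {\bf safe} if $X+z$ is elementary under every stable coloring. We write $X^*$ for $X$ together with all safe vertices.
\item $D=\phiv(F)\setminus\phibar(X)$. These colors play the role of the connecting colors.
\end{itemize}

\begin{DEF}
The triple $(X,F,\Pi)$ is a {\bf frame} under $\phiv$ if the following hold.
\begin{itemize}
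\item[{\bf F1}] Under every stable coloring, no free path has an edge in $F$ or an end in $X$.
\item[{\bf F2}] Every edge of $F$ meets $X$ or has two safe ends.
\item[{\bf F3}] Under every stable coloring, each free path whose two colors are both pivots avoids $X$.
\item[{\bf F4}] $|\Pi|\ge 2|D|+2$.
\end{itemize}
\end{DEF}

Replacing $\phiv$ by a stable coloring does not affect the set of stable colorings, the sets $X^*$ and $D$, or F1--F4. By F1, switching a free path preserves stability.

\begin{LEM}\label{lem:basic}
If $(X,F,\Pi)$ satisfies F1, then the following hold under every stable coloring.
\begin{itemize}
\item[(a)] For distinct $\alpha\in\Pi$ and $\beta\in\phibar(X)$, one $(\alpha,\beta)$-path has ends $v(\alpha)$ and $v(\beta)$. Hence every $(\alpha,\beta)$-path with an end outside $X$ is free.
\item[(b)] If $f\in F$ has its color in $\phibar(X)\setminus\Pi$, then each end of $f$ outside $X$ is safe.
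\item[(c)] No free path ends at a safe vertex, and $X^*$ is elementary.
\end{itemize}
\end{LEM}
\begin{proof}
(a) By F1, the path ending at $v(\beta)$ is not free, so it contains $v(\alpha)$.

(b) Suppose that an end $z\notin X$ of $f$ misses a color of $\phibar(X)$ under some stable coloring. By (a), after switching a free path if necessary, $z$ misses a pivot $\alpha$. The $(\alpha,\phiv(f))$-path ending at $z$ is then free and contains $f$, contrary to F1.

(c) An end of a free path misses a pivot either before or after the path is switched, so it is not safe. Suppose that two safe vertices miss the same color $\beta$, and let $\alpha\in\Pi$. Then both vertices are ends of the $(\alpha,\beta)$-path that starts at $v(\alpha)$, which is impossible.
\end{proof}

The first recoloring argument concerns a single path.

\begin{LEM}\label{lem:path}
Let $(X,F,\Pi)$ satisfy F1 and F2 under $\phiv$, with $|\Pi|>2|D|$. Let $P$ be a path in $G-X$ that starts at a safe vertex. If all colors on $P$ lie in $\phibar(X)$ and at least $2|D|$ pivots are absent from $P$, then $X\cup V(P)$ is elementary.
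\end{LEM}
\begin{proof}
Write $P=(z_0,f_1,z_1,f_2,\dots)$ and $W_j=X\cup\{z_0,\dots,z_j\}$. Choose disjoint pairs $\Pi_\delta$ ($\delta\in D$) of pivots absent from $P$, and a pivot $\sigma$ in none of these pairs. For a stable coloring $\psi$, put
\[
A_j=\psibar(W_j)\setminus\bigcup_{\delta\in D\setminus\psibar(W_j)}\Pi_\delta .
\]
Thus $A_0\subseteq A_1\subseteq\cdots$, and the pair $\Pi_\delta$ enters this sequence together with $\delta$. Call a stable coloring $\psi$ \emph{$m$-bad} if $\psi(f_j)\in A_{j-1}$ for $1\le j\le m$ and $W_m$ is not elementary.

Suppose that the lemma fails, so that $\phiv$ is $|E(P)|$-bad. Take the least $m$ for which $m$-bad colorings exist, and call these colorings \emph{bad}. Since $z_0$ is safe, $m\ge1$. Under every bad coloring $W_{m-1}$ is elementary, and therefore:
\begin{itemize}
\item[$(*)$] If $j<m$ and $z_j$ misses $\tau$, then $\tau\in A_j\setminus\phibar(X)$ and $\tau$ is absent from $f_1,\dots,f_{j+1}$. If moreover $\tau\in D$, then both colors of $\Pi_\tau$ lie in $A_j$ and are absent from $f_1,\dots,f_j$.
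\end{itemize}

\begin{CLA}
Let $\psi$ be bad, let $0\le j<m$, and let $\alpha,\beta\in\psibar(W_j)$ be distinct colors absent from $f_1,\dots,f_j$. Assume that
\begin{itemize}
\item[(i)] one of them is a pivot, or neither lies in $\phibar(X)\cup D$; and
\item[(ii)] both lie in $A_j$, or both are absent from $f_1,\dots,f_m$.
\end{itemize}
If $z_m$ misses $\alpha$, then $z_m$ misses $\beta$ under some bad coloring that agrees with $\psi$ on $f_1,\dots,f_j$ and on the missing colors of every vertex in $W_{m-1}$.
\end{CLA}

To prove the claim, we first show that the vertices $v(\alpha),v(\beta)\in W_j$ are the ends of one $(\alpha,\beta)$-path. If both lie in $X$, this is Lemma~\ref{lem:basic}(a). Otherwise let $z_i$ be the later of the two, where $i\le j$, and suppose that the path ending at $z_i$ avoids the other. Switching this path preserves stability: by (i), either it is free, or its colors are neither used on $F$ nor missing in $X$. The switch changes neither $f_1,\dots,f_i$ nor the missing colors in $W_i-z_i$, so the new coloring is $i$-bad. This contradicts the choice of $m$.

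Consequently the $(\alpha,\beta)$-path ending at $z_m$ has no end in $W_{m-1}$. Switching it preserves stability by (i), and preserves the conditions $\psi(f_l)\in A_{l-1}$ by (ii). This proves the claim. We call its application \emph{trading $\alpha$ for $\beta$ at index $j$}.

\smallskip
Next we find a bad coloring under which $z_m$ shares a missing color with some $z_j$, $j<m$. Take any bad coloring. We may assume that $z_m$ misses some $\alpha\in\phibar(X)$. We may also assume that $\alpha$ is a pivot, since otherwise it can be traded for $\sigma$ at index $0$. If $\alpha\in A_{m-1}$, let $j$ be least with $\alpha\in A_j$. If not, then $\alpha$ is absent from $f_1,\dots,f_m$, and we let $j=m-1$. In either case, by $(*)$, we can trade $\alpha$ at index $j$ for a color missing at $z_j$.

Now choose a bad coloring $\psi$, an index $j<m$ and a color $\tau\in\psibar(z_j)\cap\psibar(z_m)$ with $j$ as large as possible. Suppose that $j<m-1$, and let $\eta\in\psibar(z_{j+1})$. If $\tau\in D$, choose $\tau'\in\Pi_\tau$ different from $\psi(f_{j+1})$; otherwise let $\tau'=\tau$. If $\eta\in D$, choose any $\eta'\in\Pi_\eta$; otherwise let $\eta'=\eta$. By $(*)$, the colors
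\[
\tau,\quad \tau',\quad \eta',\quad \eta
\]
lie in $A_{j+1}$ and are absent from $f_1,\dots,f_{j+1}$, and consecutive ones are equal or satisfy (i). After at most three trades at index $j+1$, the vertex $z_m$ misses $\eta$. This contradicts the choice of $j$.

So $z_{m-1}$ and $z_m$ both miss $\tau$. By F2 and Lemma~\ref{lem:basic}(c), $f_m\notin F$. The color $\psi(f_m)\in A_{m-1}$ is missing at a vertex of $W_{m-1}$ other than $z_{m-1}$. Recoloring $f_m$ with $\tau$ makes it missing at $z_{m-1}$ too. The new coloring is $(m-1)$-bad, a contradiction.
\end{proof}

\begin{LEM}\label{lem:avoid}
Let $(X,F,\Pi)$ be a frame, $\alpha\in\Pi$ and $\beta\in\phibar(X)-\alpha$. Under every stable coloring, each free $(\alpha,\beta)$-path avoids $X$.
\end{LEM}
\begin{proof}
Suppose that a free $(\alpha,\beta)$-path $R$ meets $X$. By F3, $\beta\notin\Pi$. The ends of $R$ lie outside $X$, so $R$ finishes with a boundary edge $f$ of $X$ followed by a path $P$ in $G-X$. Switching $R$ if necessary, we may assume that $f$ has color $\alpha$.

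Consider $(X,F+f,\Pi-\alpha)$ under this coloring. It satisfies F2 and has the same set $D$. It also satisfies F1, since a free path through $f$ would violate F3 for the original frame. By Lemma~\ref{lem:basic}(b), $P$ starts at a vertex that is safe for the new triple. No color of $\Pi-\alpha$ occurs on $P$, and $|\Pi-\alpha|>2|D|$. So $X\cup V(P)$ is elementary by Lemma~\ref{lem:path}. But the last vertex of $P$ misses $\alpha$ or $\beta$, a contradiction.
\end{proof}

For a vertex set $W$ and a color set $S$, the {\bf closure} $\cl_\phiv(W,S)$ is grown from $W$ as follows: while the current set has a boundary edge whose color is missing in the set and is not in $S$, add the outer end of that edge. The result is the smallest superset of $W$ that is closed for all its missing colors outside $S$, so the order of growth is irrelevant. The {\bf span} of a frame $(X,F,\Pi)$ under $\phiv$ is $Y=\cl_\phiv(X^*,\Pi)$. Let $F^+$ consist of $F$ and all edges that meet $Y$ and have colors in $\phibar(Y)\setminus\Pi$. By F2, every edge of $F^+$ meets $Y$.

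\begin{LEM}\label{lem:span}
If $(X,F,\Pi)$ is a frame with span $Y$, then $Y$ is elementary and $(Y,F^+,\Pi)$ is a frame.
\end{LEM}
\begin{proof}
We check that two operations turn any frame $(X,F,\Pi)$ into a frame. Neither creates new stable colorings or enlarges $D$. By Lemma~\ref{lem:basic}(c), safe vertices that remain outside the vertex set stay safe. So F2 and F4 are preserved, and only F1 and F3 need attention.

The first operation adds a safe vertex $z$ to $X$. Here F1 follows from Lemma~\ref{lem:basic}(c). If F3 failed, then under some stable coloring a free path with two pivot colors would contain $z$ and avoid $X$. Its subpath from $z$ to an end omits at least $2|D|$ pivots, and its last vertex misses a pivot. This contradicts Lemma~\ref{lem:path}.

The second operation adds to $F$ all edges that meet $X$ and have colors in $\phibar(X)\setminus\Pi$. Here F1 follows from Lemma~\ref{lem:avoid}, and F3 is inherited. Afterwards the ends of these edges outside $X$ are safe, by Lemma~\ref{lem:basic}(b).

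We reach $(Y,F^+,\Pi)$ by first adding the vertices of $X^*\setminus X$ one at a time, and then alternating the two operations.
\end{proof}

\section{A result on legs}\label{sec:legs}

Let $Y$ be closed for $\alpha$. Suppose that an $(\alpha,\beta)$-path meets $Y$ and has an end $r\notin Y$. Its subpath between $r$ and the nearest vertex $w\in Y$ is an {\bf $(\alpha,\beta)$-leg} of $Y$, with {\bf root} $w$ and {\bf tip} $r$. The edge of a leg at its root has color $\beta$, so distinct $(\alpha,\beta)$-legs are vertex-disjoint.

Let $B$ be a color set, and let $U$ and $Z$ be vertex sets. A {\bf $B$-outlet} of $(U,Z)$ is either a boundary edge of $Z$ with its color in $B$, or a vertex of $Z\setminus U$ that misses a color of $B$. Thus, if a path with colors in $B$ starts in $Z$ and ends at a vertex outside $U$ that misses a color of $B$, then it contains a $B$-outlet.

\begin{LEM}\label{lem:leg}
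Let $(X,F,\Pi)$ be a frame under $\phiv$ with span $Y$. Let $w\in Y\setminus X$ and $\eta\in\phibar(w)$, and put
\[
U=\cl_\phiv(X^*,\Pi+\eta),\qquad C=\phibar(U)\setminus(\Pi+\eta).
\]
If $w$ is the root of an $(\alpha,\beta)$-leg of $Y$ with $\alpha\in C$, then there is a set $Z\supseteq U$ such that $(U,Z)$ has at most one $(C+\beta)$-outlet.
\end{LEM}

Since $Y$ is elementary, $\eta\notin\Pi$, and $\eta$ cannot be used in growing $Y$ until $w$ is present. Hence $U$ is a subset of $Y$ that contains $w$ and all vertices added before $w$.

\begin{proof}
Keeping the frame fixed, we use downward induction on $|U|$ over all stable colorings and all choices of $w,\eta,\alpha,\beta$. Put $B=C+\beta$. Let $L$ be the leg and $g$ its edge at $w$. Note that $\eta\notin B$ and that $Y$ is closed for $\alpha$ and $\eta$. We recolor in three steps.
\begin{enumerate}
\item Switch $\alpha$ and $\eta$ outside $Y$. Now $L$ is an entire $(\eta,\beta)$-path.
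\item Switch $L$. Now $g$ has color $\eta$, and it is the only boundary edge of $Y$ colored $\alpha$ or $\eta$. So $g$ begins an $(\alpha,\eta)$-leg $L'$ of $Y$.
\item Switch all $(\alpha,\eta)$-chains disjoint from $Y$. These cover all vertices outside $Y\cup V(L')$.
\end{enumerate}
Call the result $\psi$. Among the edges meeting $Y$, only $g$ has changed color, and $g\notin F$ by F2. The only change of missing colors in $Y$ is that $w$ misses $\beta$ instead of $\eta$. Hence $\psi$ is stable, and the span $Y'$ under $\psi$ contains $U$. By Lemma~\ref{lem:span}, $Y'$ is elementary under $\psi$. In particular $\beta\notin\Pi$, so $B\subseteq\psibar(U)\setminus\Pi$. It follows that $(U,Y')$ has no $B$-outlet under $\psi$.

Outside $Y$, the first two steps turn colors of $B$, whether used or missing, into colors of $B-\alpha+\eta$. The third step turns $\eta$ back into $\alpha$, except on $L'$. This gives the following.
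\begin{itemize}
\item[$(\dagger)$] If $\phiv(f)\in B$, then either $\psi(f)\in B$, or $f$ lies on $L'$ and $\psi(f)=\eta$. If a vertex outside $U$ misses a color of $B$ under $\phiv$, then under $\psi$ either it misses a color of $B$, or it is the tip of $L'$ and misses $\eta$.
\end{itemize}
So each $B$-outlet of $(U,Y')$ under $\phiv$ is the tip of $L'$ or an edge of $L'$ with $\psi$-color $\eta$. Traverse $L'$ from $w$, and let $w'$ be its last vertex in $Y'$.

If $w'=w$, then $g$ is the only possible outlet, and we take $Z=Y'$.

If $w'$ is the tip, then it misses $\eta$ under $\psi$, because $\alpha$ is already missing in $U$. So $Y'$ is closed for $\eta$ under $\psi$. Then $w'$ is the only possible outlet, and again we take $Z=Y'$.

Otherwise $w'\notin Y$, and under $\psi$ the rest of $L'$ is an $(\alpha,\eta)$-leg of $Y'$ with root $w'$. As $Y'$ is not closed for $\eta$, we have $\eta\notin\psibar(Y')$. Choose $\eta'\in\psibar(w')$, and define $U'$ and $C'$ from $\psi$ and $\eta'$ as in the statement. Since $\eta'\notin\psibar(U)$, we have $U'\supseteq U+w'$ and $C'\supseteq B$. By induction, there is $Z\supseteq U'$ such that $(U',Z)$ has at most one $(C'+\eta)$-outlet under $\psi$. No vertex of $U'\setminus U$ misses a color of $B+\eta$ under $\psi$. So, by $(\dagger)$, every $B$-outlet of $(U,Z)$ under $\phiv$ is a $(C'+\eta)$-outlet of $(U',Z)$ under $\psi$, and $Z$ is as required.
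\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We stack frames, each on the span of the previous one, for as long as possible. The last span will turn out to be closed and to have no defective color. Fix a color $\gamma$ that is missing at $y$ under the given coloring.

\begin{DEF}
Let $\phiv$ be a coloring with $\gamma\in\phibar(y)$. A {\bf ladder} under $\phiv$ is a sequence of frames $(X_i,F_i,\Pi_i)$, $0\le i\le n$, such that
\begin{itemize}
\item $X_0=\{x\}$, and $\gamma\notin\Pi_i$ for $0\le i\le n$;
\item $(X_i,F_i,\Pi_i)$ has span $X_{i+1}\ne X_i$ for $0\le i\le n$; and
\item $F_{i+1}\supseteq F_i^+$ for $0\le i<n$.
\end{itemize}
The last span $Y=X_{n+1}$ is the {\bf top} of the ladder.
\end{DEF}

The triple $(\{x\},\emptyset,\phibar(x))$ is a frame, and $y$ is safe for every frame on $\{x\}$. So ladders exist, and $y\in X_1$ in each of them. Clearly $n<|V(G)|$.

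\subsection{Properties of ladders}

Fix a ladder under $\phiv$ with top $Y$. For $i\ge1$, the set $X_i$ is elementary and closed for $\gamma$. Hence all $|X_i|$ are odd. Order $Y$ by listing $x$, then $y$, and then the other vertices as they enter the successive spans, with $X_i^*$ preceding the rest of $X_{i+1}$.

Call a coloring {\bf $Y$-stable} if it is stable for the frame $(Y,F_n^+,\Pi_n)$ of Lemma~\ref{lem:span}. Such a coloring is stable for every frame of the ladder, so the sets $X_i^*$ are unchanged. For each color in $\phibar(X_{i+1})\setminus\Pi_i$, the set of edges of that color meeting $X_{i+1}$ is also unchanged, because each vertex of $X_{i+1}$ either misses the color or has it on an edge of $F_i^+$. Therefore, under every $Y$-stable coloring, the same frames form a ladder with the same spans and the same order.

\begin{LEM}\label{lem:cut}
For each $w\in Y\setminus\{x,y\}$ there is a color $\gamma_w\in\phibar(Y)-\gamma$ with the following property. If $w$ is the root of a $(\gamma,\beta)$-leg of $Y$ under a $Y$-stable coloring, then there is a set $Z$, containing $w$ and all earlier vertices of $Y$, such that $(Y,Z)$ has at most one $\{\gamma,\gamma_w,\beta\}$-outlet under that coloring.
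\end{LEM}
\begin{proof}
Let $w\in X_{i+1}\setminus X_i$, fix $\eta\in\phibar(w)$, and define $U$ and $C$ as in Lemma~\ref{lem:leg} for the frame $(X_i,F_i,\Pi_i)$. These sets are the same under all $Y$-stable colorings. The set $U$ contains $w$ and all earlier vertices, and $\gamma\in C$. So $U$ is closed for $\gamma$, and $|U|$ is odd. As $|X_i|$ is odd too, $U\setminus X_i$ has a vertex other than $w$. This vertex misses a color $\gamma_w\ne\gamma$ (recall that $y$ misses two colors), and $\gamma_w\in C$. A $(\gamma,\beta)$-leg of $Y$ with root $w$ is also a leg of $X_{i+1}$. Since $U\subseteq Y$, Lemma~\ref{lem:leg} gives the required set $Z$.
\end{proof}

\begin{LEM}\label{lem:one}
Consider a $Y$-stable coloring under which $Y$ is closed for $\alpha\in\phibar(Y)$. For every $\beta\neq\alpha$, the only $(\alpha,\beta)$-path meeting $Y$ is the one that ends at $v(\alpha)$.
\end{LEM}
\begin{proof}
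If $\beta\in\Pi_n$, apply Lemmas~\ref{lem:basic}(a) and~\ref{lem:avoid} to the frame $(Y,F_n^+,\Pi_n)$. If $\beta\in\phibar(Y)\setminus\Pi_n$, then $Y$ is closed for both colors, so an $(\alpha,\beta)$-path meeting $Y$ lies inside $Y$ and has ends $v(\alpha)$ and $v(\beta)$.

Now let $\beta\notin\phibar(Y)$, and suppose that a second $(\alpha,\beta)$-path meets $Y$. The two paths have three ends outside $Y$, so $Y$ has three $(\alpha,\beta)$-legs. Switching $\alpha$ and $\gamma$ outside $Y$ keeps the coloring $Y$-stable and turns them into $(\gamma,\beta)$-legs. The last of their three roots is neither $x$ nor $y$. Lemma~\ref{lem:cut}, applied to it, gives a set $Z$ that contains all three roots and has at most one outlet. But each of the three legs contains an outlet, a contradiction.
\end{proof}

\subsection{Extending a ladder}

Choose a coloring $\phiv$ and a ladder under $\phiv$ with $n$ as large as possible. Let $Y$ be its top, and let $D_n=\phiv(F_n)\setminus\phibar(X_n)$. By parity, $Y\setminus X_n$ has at least two vertices, and each of them misses a color other than $\gamma$. Hence
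\begin{equation}\label{eq:count}
|\phibar(Y)-\gamma|\ \ge\ |\Pi_n|+2\ \ge\ 2|D_n|+4,
\qquad\text{while}\qquad
\phiv(F_n^+)\setminus\phibar(Y)\subseteq D_n .
\end{equation}
We rule out two cases by constructing a longer ladder in each.

\begin{case}
\emph{Some color $\theta\in\phibar(Y)$ occurs on a boundary edge of $Y$.}
\end{case}

Put $\Pi=\phibar(Y)\setminus\{\gamma,\theta\}$. The triple $(Y,F_n^+,\Pi)$ satisfies F2, and it satisfies F4 by~\eqref{eq:count}. To verify F1 and F3, take a $Y$-stable coloring, a color $\alpha\in\Pi$, and an $(\alpha,\beta)$-path $R$ that does not contain $v(\alpha)$. If $\alpha\notin\Pi_n$, then $Y$ is closed for $\alpha$, so $R$ avoids $Y$ by Lemma~\ref{lem:one}. If $\alpha\in\Pi_n$, then $R$ is free for the frame $(Y,F_n^+,\Pi_n)$. Thus $R$ has no edge in $F_n^+$ and no end in $Y$, and by Lemma~\ref{lem:avoid} it avoids $Y$ when $\beta\in\Pi$. So $(Y,F_n^+,\Pi)$ is a frame. Its span is larger than $Y$ because $\theta\notin\Pi$, and this contradicts the choice of $n$.

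\begin{case}
\emph{$Y$ is closed and has a defective color $\delta$.}
\end{case}

By parity, at least three boundary edges of $Y$ have color $\delta$. Let $g$ be the one whose end $w$ in $Y$ comes last. Then $w\notin\{x,y\}$. Put $\Pi=\phibar(Y)-\gamma$, and let $F$ consist of $F_n^+$ and all edges that meet $Y$ and have colors in $\phibar(Y)+\delta$. Every coloring that is stable for $(Y,F,\Pi)$ is $Y$-stable, keeps $Y$ closed, and has the same $\delta$-edges meeting $Y$. So all free paths avoid $Y$ by Lemma~\ref{lem:one}. Together with~\eqref{eq:count}, this shows that $(Y,F,\Pi)$ is a frame.

By the choice of $n$, this frame has no safe vertex. Hence, under some stable coloring, the outer end of $g$ misses a color of $\phibar(Y)$. After a switch outside $Y$, it misses $\gamma$. Rename this stable coloring $\phiv$. Now $g$ alone is a $(\gamma,\delta)$-leg of $Y$, and by Lemma~\ref{lem:one} there is no other. So every other boundary edge of color $\delta$ lies on an {\bf ear}: a subpath of a $(\gamma,\delta)$-chain that begins and ends with boundary edges of $Y$ and has all its inner vertices outside $Y$. There is at least one ear, and no ear contains $g$. Let $F'$ consist of $F$ and the edges of all ears.

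We claim that $(Y,F',\Pi)$ satisfies F1. Suppose not. Free paths avoid $Y$, so under some coloring stable for this triple, a free $(\alpha,\beta)$-path $R$ with $\alpha\in\Pi$ contains an edge $f$ of an ear $Q$. Then $\beta\in\{\gamma,\delta\}$. Switching $\alpha$ and $\gamma_w$ outside $Y$ changes no edge of $F'$, so we may assume that $\alpha=\gamma_w$.

The ears have kept their colors, and they contain all boundary edges of color $\delta$ except $g$. Hence the $(\gamma,\delta)$-chain that leaves $Y$ along $g$ cannot return, and $w$ is still the root of a $(\gamma,\delta)$-leg. Let $Z$ be given by Lemma~\ref{lem:cut}, so that $(Y,Z)$ has at most one $\{\gamma,\gamma_w,\delta\}$-outlet. Both ends of $Q$ precede $w$, so they lie in $Z$. Therefore all of $Q$ lies in $Z$, since otherwise $Q$ would contain two boundary edges of $Z$. In particular, both ends of $f$ lie in $Z$. But then each of the two components of $R-f$ contains an outlet. This contradiction proves the claim.

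Every inner vertex of an ear is incident with a $\gamma$-edge of $F'$, so it is safe for $(Y,F',\Pi)$ by Lemma~\ref{lem:basic}(b). This gives F2, while F3 and F4 are inherited from $(Y,F,\Pi)$. So $(Y,F',\Pi)$ is a frame whose span contains the ears. Again this contradicts the choice of $n$.

\medskip
We conclude that $Y$ is elementary, closed and without defective colors. Thus, for each color, the edges of that color inside $Y$ cover all vertices of $Y$ but one. Counting $e$ as well, $G[Y]$ has $k(|Y|-1)/2+1$ edges. As $|Y|$ is odd, $G[Y]$ is not $k$-edge-colorable, and so $G=G[Y]$ by criticality.

Finally, take any coloring of $G-e$. Its $k$ color classes contain $k(|V(G)|-1)/2$ edges in total, and each contains at most $(|V(G)|-1)/2$. So each color is missing at exactly one vertex, and $V(G)$ is elementary. This proves Theorem~\ref{thm:main}, and with it Theorem~\ref{thm:CJ}. \qed

\begin{REM}
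Safe vertices are defined by quantifying over all stable colorings. This is why no tree has to be maintained during a recoloring. It also means that the proof, as it stands, does not give a polynomial-time coloring algorithm; for that, see~\cite{Jing}.
\end{REM}

\end{document}
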